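# Fourier–Mukai partners of a hyperkähler manifold of non-maximal Picard number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a derived global Torelli theorem for projective hyperkähler manifolds of any deformation type with $b_2\ge 5$ and non-maximal Picard number, and give two applications.

## Introduction

This note concerns the Fourier–Mukai (FM) partners of a projective hyperkähler manifold $X$. We assume $b_2(X)\ge 5$ and make no other assumption on the deformation type.

For K3 surfaces, Mukai and Orlov showed that derived equivalence is decided by the Hodge structure on the Mukai lattice [Mu, Or]. The description of FM partners in [HLOY1] rests on that theorem. In higher dimension, Taelman [Ta] showed that an equivalence acts on the extended Mukai lattice $\mathbf Q\alpha\oplus H^2(X,\mathbf Q)\oplus\mathbf Q\beta$. A composite of such actions and of parallel transports is called a *derived parallel transport operator*. Our main result is the converse statement (Theorem 2.1, which also allows Brauer classes).

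**Theorem.** *Let $X,Y$ be projective hyperkähler manifolds with $b_2\ge5$ and $\rho(X)<b_2-2$. Let $\varphi$ be a derived parallel transport operator from $X$ to $Y$ which preserves the Hodge structures.*

1. *$X$ is derived equivalent to a hyperkähler birational model of $Y$.*
2. *Suppose that some derived parallel transport operator starting at $X$ moves the line spanned by the class of a point. Then $\varphi$ is induced by an equivalence $D(X)\simeq D(Y)$.*

The hypothesis in (2) is a condition on the deformation type. One equivalence with a kernel of non-zero rank, on one member of the type, suffices. It therefore holds for $K3^{[n]}$ type [Ma2] and for generalized Kummer type [DWZ].

The first application determines the action of the autoequivalences. It also shows that in Picard number one and degree $2d$ there are at least $c\cdot 2^{\tau(d)}$ FM partners, where $\tau(d)$ counts the primes dividing $d$ (Corollaries 5.1 and 5.2). The second shows that derived equivalence survives specialization (Corollary 6.1).

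The closest earlier results are for $K3^{[n]}$ type. Beckmann [Be] found an integral lattice preserved by equivalences. Kapustka–Kapustka [KK] and Zhang [Zh] lifted Hodge isometries to equivalences under numerical conditions. Birational manifolds were treated in [MSYZ], and for Kummer type in [DWZ]. These constructions follow Markman [Ma2] in moving a stable vector bundle along twistor lines, so they need an explicit locally free kernel.

We work with an arbitrary kernel. We deform it locally by semiregularity, in the spirit of [BF, To, HMS, AT]. We then spread the resulting open set over the moduli space by Ratner's theorem. This use of Ratner's theorem, including horospheres inside the Kähler cone, is Verbitsky's idea [Ve2]. Our way of crossing a wall of the Kähler cone is taken from [MSYZ].

We do not treat maximal Picard number, and we do not verify the hypothesis of (2) for O'Grady's two types. As in the usual global Torelli theorem, computing the monodromy group of a given type is a separate problem.

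Section 1 fixes notation. Section 2 reduces the theorem to three propositions, which are proved in Sections 3 and 4. Sections 5 and 6 contain the applications.

## §1. A review of hyperkähler manifolds and their derived categories

We work over $\mathbf C$. A hyperkähler manifold is an irreducible holomorphic symplectic manifold. It has dimension $2n$, second Betti number $b\ge5$, and holomorphic two-form $\sigma$. An FM partner of a projective hyperkähler manifold is again hyperkähler [HN].

Let $\Lambda$ be the Beauville–Bogomolov lattice, rescaled if necessary to be even. Let $\mathfrak M$ be a connected component of the moduli space of $\Lambda$-marked manifolds. For $X\in\mathfrak M$, we write $P_X=\langle\mathrm{Re}\,\sigma,\mathrm{Im}\,\sigma\rangle$ for the period plane and $K_X\subset C_X\subset P_X^\perp$ for the Kähler and positive cones.

**Theorem 1.1** [Hu, Ve1, Ma1, AV1, AV2].

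1. *The period map of $\mathfrak M$ is a surjective local isomorphism, and manifolds with the same period are bimeromorphic. The frames $(\mathrm{Re}\,\sigma,\mathrm{Im}\,\sigma,\kappa)$, $\kappa\in C_X$, all define the same orientation of the positive three-spaces of $\Lambda_{\mathbf R}$. The stabilizer $\mathrm{Mon}$ of $\mathfrak M$ has finite index in $O(\Lambda)$.*
2. *$X$ is projective if and only if $NS(X)$ contains a class of positive square.*
3. *There is a set $\mathcal W\subset\Lambda$ of vectors, whose squares are negative and bounded below, with the following property. The map $X\mapsto K_X$ is a bijection between the points of $\mathfrak M$ with a given period and the chambers cut out of the positive cone by the walls $z^\perp$, $z\in\mathcal W\cap NS$. These walls are locally finite.*

*The extended lattice.* Put $\tilde\Lambda=\mathbf Z\alpha\oplus\Lambda\oplus\mathbf Z\beta$, with $\alpha,\beta$ isotropic, orthogonal to $\Lambda$, and $(\alpha,\beta)=-1$. For $f$ isotropic and $a\perp f$, the Eichler transvection is
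$$E_{f,a}(w)=w+(w,f)a-(w,a)f-\tfrac12a^2(w,f)f .$$
We write $e^\lambda=E_{\beta,-\lambda}$ for $\lambda\in\Lambda_{\mathbf C}$.

The Lie algebra $\mathfrak g=\mathfrak{so}(\tilde\Lambda_{\mathbf Q})$ acts faithfully on $H^*(X,\mathbf Q)$, compatibly with parallel transport [LL, Ta]. The element $e^\lambda$ acts as cup product with $\exp\lambda$. The operator equal to $p-q$ on $H^{p,q}$ belongs to $\mathfrak g_{\mathbf C}$.

An *operator* $\varphi:\mathfrak M\to\mathfrak M'$ is a similitude $\tilde\Lambda_{\mathbf Q}\to\tilde\Lambda'_{\mathbf Q}$ with positive multiplier, taken up to a scalar. An isomorphism $g:H^*(X,\mathbf Q)\to H^*(Y,\mathbf Q)$ *induces* $\varphi$ if $g\xi g^{-1}$ is the action of $\varphi\xi\varphi^{-1}$ for every $\xi\in\mathfrak g$.

**Theorem 1.2** [Ta]. *The cohomological transform $\Phi^H$ of an equivalence $\Phi:D(X)\simeq D(Y)$ induces an operator which sends $\mathbf C\sigma_X$ to $\mathbf C\sigma_Y$. It preserves the subalgebra generated by $H^2$. As a $\mathfrak g$-module, this subalgebra is the trace-free part of $\mathrm{Sym}^n\tilde\Lambda_{\mathbf Q}$, and the class of a point is a multiple of $\beta^n$.*

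**Definition 1.3.** Let $\mathcal G$ be the groupoid whose objects are the components $\mathfrak M$, generated by the changes of marking and the operators of Theorem 1.2. Its morphisms are the *derived parallel transport operators*.

Let $\varphi$ be an operator and put $v=\varphi^{-1}\beta$. We call $\varphi$

- *parabolic* if $v\in\mathbf Q\beta$;
- *transverse* if $(v,\beta)\neq0$;
- *isotropic* otherwise.

We say that $X\in\mathfrak M$ is of *non-parabolic type* if some morphism of $\mathcal G$ starting at $\mathfrak M$ is not parabolic.

Let $\Pi$ be the group generated by $\mathrm{Mon}$ and the $e^\lambda$, $\lambda\in\Lambda$. It has finite index in the stabilizer of $\beta$ in $O(\tilde\Lambda)$. It lies in $\mathcal G(\mathfrak M,\mathfrak M)$, because $\Lambda$ is generated by classes of positive square, and each of these is the class of a line bundle on a projective member of $\mathfrak M$.

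*Twisted manifolds.* Let $\tilde{\mathfrak M}$ be the space of pairs $x=(X,c)$ with $X\in\mathfrak M$ and $c\in H^{0,2}(X)=\mathbf C\bar\sigma$. The period of $x$ is the line
$$\ell(x)=\mathbf Ce^c\sigma=\mathbf C(\sigma+(c,\sigma)\beta)\subset\beta^\perp .$$
The filtration $F^k(x)=e^c\bigoplus_{p-q\ge k}H^{p,q}$ is the filtration of the $\mathfrak g_{\mathbf C}$-module $H^*(X,\mathbf C)$ attached to the parabolic subalgebra stabilizing $\ell(x)$. Hence an isomorphism inducing $\varphi$ carries $F^\bullet(x)$ to $F^\bullet(y)$ if and only if $\varphi\ell(x)=\ell(y)$.

We call $x$ *algebraic* if $X$ is projective and $c=B^{0,2}$ for some $B\in\Lambda_{\mathbf Q}$. Let $T(x)$ be the smallest rational subspace whose complexification contains $\ell(x)$. By Theorem 1.1(2), $x$ is algebraic if and only if $T(x)$ is non-degenerate of signature $(2,k)$, and then $T(x)=e^BT(X)_{\mathbf Q}$. We call an algebraic $x$ *non-maximal* if $k\ge1$, that is, if $\rho(X)<b-2$.

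Let $\theta$ be a $d$-closed $(0,2)$-form on a compact Kähler manifold. A *$\theta$-complex* is a finite graded smooth vector bundle $E$ together with an operator $\mathsf D$ of total degree one on $A^{0,*}(E)$, which satisfies the Leibniz rule for $\bar\partial$ and the equation
$$\mathsf D^2=-2\pi i\,\theta .$$
Locally $\theta$ is $\bar\partial$-exact. So by [Bl], $(E,\mathsf D)$ defines a perfect complex twisted by $\exp(2\pi i\theta)\in H^2(\mathcal O^*)$, and Ext groups are computed by the elliptic complexes $A^{0,*}(\mathrm{Hom}(E,E'))$.

If the manifold is projective and the twist is torsion, there is a non-zero twisted vector bundle [dJ]. By GAGA, the $\theta$-complexes then represent exactly the objects of the usual twisted derived category. For algebraic $x$ we denote this category by $D(x)$.

The twisted Chern character of [HS] is here the topological class $\mathrm{ch}(E)$. It lies in $e^\theta\bigoplus_{p\ge q}H^{p,q}$. A kernel for a functor $\Phi:D(X,c)\to D(Y,c')$ is a $(c'-c)$-complex on $X\times Y$, and $\Phi^H$ is the correspondence $\mathrm{ch}(E)\sqrt{\mathrm{td}}$.

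**Definition 1.4.** For an operator $\varphi:\mathfrak M\to\mathfrak M'$, put
$$Z_\varphi=\{(x,y)\in\tilde{\mathfrak M}\times\tilde{\mathfrak M}'\mid\varphi\ell(x)=\ell(y)\}.$$
An algebraic point $(x,y)\in Z_\varphi$ is *good* if there is an FM equivalence $\Phi:D(x)\simeq D(y)$ such that $\Phi^H$ induces $\varphi$. We then also call the period $\ell(x)$ good. The operator $\varphi$ is *realized* if $Z_\varphi$ has a good point.

The map $(x,y)\mapsto\ell(x)$ is a surjective local isomorphism from $Z_\varphi$ to the space of periods orthogonal to $\beta$ and $v$.

The group $\Pi$ acts on $\tilde{\mathfrak M}$. For algebraic $x$ and $\pi\in\Pi$, the pair $(x,\pi x)$ is good for $\pi$. Indeed, for $\pi=e^\lambda$ we tensor with a smooth line bundle of class $\lambda$, which is a $\lambda^{0,2}$-complex. Therefore
$$\Gamma_\varphi=\{\pi\in\Pi\mid\varphi\pi\varphi^{-1}\in\Pi'\}$$
acts on $Z_\varphi$ and preserves the set of good points. It is an arithmetic subgroup of the pointwise stabilizer of $\beta$ and $v$.

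## §2. The derived Torelli theorem

**Theorem 2.1.** *Let $\varphi\in\mathcal G(\mathfrak M,\mathfrak M')$, and let $(x,y)\in Z_\varphi$ be algebraic and non-maximal.*

1. *There is a point $y'\in\tilde{\mathfrak M}'$ with $\ell(y')=\ell(y)$ such that $(x,y')$ is good.*
2. *If $X$ is of non-parabolic type, then $(x,y)$ is good.*

The theorem of the Introduction is the case $x=(X,0)$, $y=(Y,0)$.

Suppose that $\varphi$ is not isotropic. If it is transverse, let $B\in\Lambda_{\mathbf Q}$ be the class with $v\in\mathbf Qe^B\alpha$. If it is parabolic, let $B\in\Lambda_{\mathbf Q}$ be arbitrary. Define a similitude
$$\psi:\Lambda_{\mathbf Q}\to\beta^\perp/\beta=\Lambda'_{\mathbf Q},\qquad\psi(\mu)=\varphi(e^B\mu)\bmod\beta .$$
In the parabolic case it does not depend on $B$. We choose the sign of $\varphi$ so that $\psi$ respects the orientations of Theorem 1.1(1).

A point $(x,y)\in Z_\varphi$ is *matched* if $\psi(K_X)\cap K_Y\ne\emptyset$. By Theorem 1.1(3), every $x$ with $\ell(x)\perp v$ belongs to a matched point.

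Theorem 2.1 follows from three propositions.

**Proposition 2.2.** *If $\varphi$ is realized and not isotropic, then every matched, algebraic, non-maximal point of $Z_\varphi$ is good.*

**Proposition 2.3.** *Every morphism of $\mathcal G$ is realized. If the type of $\mathfrak M$ is non-parabolic, then $\mathcal G(\mathfrak M,\mathfrak M)$ contains the operators given by a finite index subgroup $\Delta\subset O(\tilde\Lambda)$.*

**Proposition 2.4.** *Suppose that the type of $\mathfrak M$ is non-parabolic. If $x,x'\in\tilde{\mathfrak M}$ are algebraic and non-maximal and have the same period, then $(x,x')$ is good for the identity operator.*

*Proof of Theorem 2.1.* If $\varphi$ is parabolic, choose $y'$ matched with $x$ and apply Propositions 2.2 and 2.3. This gives (1) in that case, so it remains to prove (2).

Write $x=(X,B^{0,2})$. For $a\in NS(X)$ put
$$\chi_a=e^BE_{\alpha,a}e^{-B},\qquad w_a=\chi_a^{-1}\beta=e^B\big(\tfrac12a^2\alpha+a+\beta\big).\tag{2.1}$$
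The isometry $\chi_a$ fixes $T(x)$ pointwise. There is an integer $k>0$ such that $\chi_a\in\Delta$ for all $a\in k\,NS(X)$.

The corresponding vectors $w_a$ span the non-degenerate space $T(x)^\perp$, which contains $\beta$ and $v$. Thus $(w_a,\beta)$ and $(w_a,v)$ are non-zero polynomials in $a$. Choose $a\in k\,NS(X)$ at which neither vanishes. Then $\chi_a$ and $\varphi\chi_a^{-1}$ are both transverse, and they are realized by Proposition 2.3.

Choose $x''$ matched with $x$ for $\chi_a$, and $y'$ matched with $x''$ for $\varphi\chi_a^{-1}$. Then $\ell(y')=\ell(y)$. Propositions 2.2 and 2.4 give equivalences
$$D(x)\simeq D(x'')\simeq D(y')\simeq D(y),$$
and their composite induces $\varphi$. ∎

## §3. Deformations of an equivalence

**Lemma 3.1.** *Every good point of $Z_\varphi$ has a neighborhood in which all algebraic points are good.*

*Proof.* Let $\Phi$ be the equivalence at the good point, and let $\mathcal P=(E,\mathsf D)$ be its kernel on $M=X\times Y$. Nearby points $s\in Z_\varphi$ give a smooth family of Kähler manifolds $M_s$ with closed $(0,2)$-forms $\theta_s$. We take the good point to be $s=0$.

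*Step 1: $\mathcal P$ is semiregular.* Let $\nabla'$ be a $(1,0)$-connection on $E$ and put $R=[\mathsf D,\nabla']$. Since $\partial\theta_0=0$, we have $[\mathsf D,R]=0$. The class of $R$ is the Atiyah class $\mathrm{at}\in\mathrm{Ext}^1(\mathcal P,\mathcal P\otimes\Omega^1_M)$. We claim that
$$\mathrm{sr}:\mathrm{Ext}^2(\mathcal P,\mathcal P)\to\bigoplus_pH^{p+2}(M,\Omega^p),\qquad\xi\mapsto\big(\mathrm{tr}(\xi\cdot\mathrm{at}^p)\big)_p$$
is injective.

Contracting the powers of $\mathrm{at}$ with polyvectors on $X$ gives a morphism
$$\bigoplus_p\wedge^pT_X[-p]\longrightarrow R\mathrm{pr}_{X*}R\mathcal Hom(\mathcal P,\mathcal P).\tag{3.1}$$
Consider its derived fibre at a point $t\in X$. The functor $\Phi$ identifies the algebra $\mathrm{Ext}^*(\mathcal P_t,\mathcal P_t)$ with $\mathrm{Ext}^*(\mathcal O_t,\mathcal O_t)=\wedge^*T_tX$. In degree one, (3.1) is the Kodaira–Spencer map of the family $\mathcal P_t$, which is this identification up to sign. In degree $p$ it is the antisymmetrized product. Hence (3.1) is an isomorphism.

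It follows that $\mathrm{Ext}^{4n-2}(\mathcal P,\mathcal P)$ is spanned by the contractions $\langle\zeta,\mathrm{at}^p\rangle$ with $\zeta\in H^*(X,\wedge^pT_X)$. We have
$$\mathrm{tr}(\xi\cdot\langle\zeta,\mathrm{at}^p\rangle)=\pm\langle\zeta,\mathrm{tr}(\xi\cdot\mathrm{at}^p)\rangle .$$
As $K_M$ is trivial, the claim follows from Serre duality.

*Step 2: the Kuranishi obstruction.* Identify the $(0,q)$-forms on $M_s$ with those on $M$ by projection. Extend $\mathsf D$ to a smooth family of degree one operators $\mathsf D_s$ satisfying the Leibniz rule for $\bar\partial_s$. Let $\delta=[\mathsf D,\cdot\,]$, and let $\delta^*$ be its adjoint for some metrics. For $\eta\in A^{0,*}(\mathrm{End}\,E)$ of total degree one, put
$$F(s,\eta)=(\mathsf D_s+\eta)^2+2\pi i\,\theta_s .$$

We use Sobolev norms of high order. Since $\delta:\mathrm{im}\,\delta^*\to\mathrm{im}\,\delta$ is an isomorphism, the implicit function theorem gives $\eta_s\in\mathrm{im}\,\delta^*$, with $\eta_0=0$, such that $F_s=F(s,\eta_s)$ satisfies $\delta^*F_s=0$. By elliptic regularity $\eta_s$ is smooth.

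The Bianchi identity $[\mathsf D_s+\eta_s,F_s]=0$ shows that $\delta F_s=o(\|F_s\|)$ as $s\to0$, in the norm of one order lower. Let $H_s\in\mathrm{Ext}^2(\mathcal P,\mathcal P)$ be the harmonic part of $F_s$. The elliptic estimate gives
$$F_s=H_s+o(\|H_s\|).\tag{3.2}$$

*Step 3: the obstruction vanishes.* Extend $\nabla'$ to $(1,0)$-connections $\nabla'_s$ and put $R_s=[\mathsf D_s+\eta_s,\nabla'_s]$. Apply Quillen's formula [Qu] to the superconnection $\mathsf D_s+\eta_s+\nabla'_s$. It shows that the closed form
$$\Theta_s=\mathrm{str}\exp\big(-F_s-R_s-(\nabla'_s)^2\big)$$
represents $e^{-\theta_s}\mathrm{ch}(E)$, up to a power of $2\pi i$ in each degree.

Give a $(p,q)$-form with values in $\mathrm{End}^jE$ the weight $q+j-p$. Then $F_s$, $R_s$ and $(\nabla'_s)^2$ have weights $2$, $0$ and $-2$. Hence
$$\sum_p\Theta_s^{p,p+2}=-\mathrm{str}(F_s\,e^{-R_s})+O(\|F_s\|^2).\tag{3.3}$$

Since $s\in Z_\varphi$, the parallel transport of $\Phi^H$ preserves the filtrations $F^\bullet$. Equivalently, $e^{-\theta_s}\mathrm{ch}(E)$ has no Hodge component of type $(p,q)$ with $q>p$. So the left side of (3.3) pairs to zero with the harmonic forms of complementary type on $M_s$. These forms vary continuously with $s$, and $R_s\to R$. With (3.2), this gives
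$$\mathrm{sr}(H_s)=o(\|H_s\|).$$
By Step 1, $H_s=0$ for small $s$, and so $F_s=0$. Thus $\mathcal P_s=(E,\mathsf D_s+\eta_s)$ is a $\theta_s$-complex.

*Step 4: $\mathcal P_s$ gives an equivalence.* Let $s$ be small and algebraic. Let $\Phi_s$ be the functor with kernel $\mathcal P_s$, and let $\Psi_s$ be its right adjoint. Their kernels have the same topological classes as at $s=0$. So $\Phi_s^H$ induces $\varphi$, and $\Psi_s^H\Phi_s^H=\mathrm{id}$.

For $t\in X_s$ put $Q=\Psi_s\Phi_s\mathcal O_t$. Then
$$\mathrm{Ext}^i(\mathcal O_{t'},Q)=\mathrm{Ext}^i(\mathcal P_{s,t'},\mathcal P_{s,t}).$$
These groups are the cohomology of a continuous family of elliptic complexes, so their dimensions are upper semicontinuous in $(s,t,t')$. At $s=0$ they vanish unless $t'=t$ and $0\le i\le2n$. By compactness of $X$, for small $s$ they vanish unless $0\le i\le2n$ and $t'$ lies in a coordinate ball around $t$.

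The support of $Q$ is therefore finite. If $j\le j'$ are the extreme degrees of its cohomology at $t'$, then $\mathrm{Ext}^{j}(\mathcal O_{t'},Q)$ and $\mathrm{Ext}^{j'+2n}(\mathcal O_{t'},Q)$ are non-zero. Hence $Q$ is a sheaf. Its length is one because $\Psi_s^H\Phi_s^H=\mathrm{id}$. Since $\mathrm{Hom}(\mathcal O_t,Q)=\mathrm{End}(\mathcal P_{s,t})\ne0$, we get $Q\simeq\mathcal O_t$.

So the objects $\mathcal P_{s,t}$ are simple, mutually orthogonal, and have self-extensions only in degrees $0,\dots,2n$. As the canonical bundles are trivial, the twisted Bondal–Orlov–Bridgeland criterion [Ca, Theorem 3.2.1] shows that $\Phi_s$ is an equivalence. ∎

**Lemma 3.2.** *Let $T\subset\langle\beta,v\rangle^\perp$ be a rational subspace of signature $(2,k)$ with $k\ge1$, and let $\mathcal D_T$ be a connected component of its period domain. If the good periods form a non-meagre subset of $\mathcal D_T$, then they contain the complement of a proper closed analytic subset.*

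*Proof.* After discarding a meagre set, we need only consider good points $(x,y)$ with $T(x)=T$. For such a point choose twisted vector bundles $V,V'$ on $x,y$. Then $T=e^BT(X)_{\mathbf Q}$ with $B=c_1(V)/\mathrm{rk}\,V$. Regard the kernel as a complex of bimodules over the Azumaya algebras $\mathrm{End}\,V$ and $\mathrm{End}\,V'$.

Spread out $X$, $Y$, generators of their Picard groups, the two algebras and the kernel over a smooth irreducible variety $S$ defined over $\bar{\mathbf Q}$. After shrinking $S$, every fibre is an equivalence.

Over the universal cover $\tilde S$ of $S(\mathbf C)$, transport the markings and the smooth bundles $V,V'$. At $s\in\tilde S$, the Azumaya algebra makes $V$ a $c_s$-complex, where $c_s$ is the $(0,2)$-part of $B$ on $X_s$. The same holds for $V'$. The Chern character of the kernel is constant. We thus obtain a holomorphic map $\tilde S\to\mathcal D_T$ whose values are good periods.

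Only countably many such maps occur, and their images cover a non-meagre set. So one of them is generically submersive.

Let $\Gamma_T\subset O(T)$ be a torsion-free arithmetic group which preserves $\mathcal D_T$ and whose elements, extended by the identity on $T^\perp$, lie in $\Gamma_\varphi$. A finite étale cover of $S$ maps to $\Gamma_T\backslash\mathcal D_T$. This map is algebraic by Borel's theorem [Bo], so its image contains a non-empty Zariski open set. Since $\Gamma_T$ preserves good periods, the lemma follows. ∎

## §4. Proofs of the propositions

Let $G=SO^0(\Lambda_{\mathbf R})$. Let $\mathcal F$ be the set of pairs $(P,\kappa)$, where $P$ is an oriented positive plane and $\kappa$ is a unit vector in the positive cone of $P^\perp$. For a positive vector $u\in\Lambda$, let $\mathcal F_u\subset\mathcal F$ be the subset where $u\in P$. The group $G$ is transitive on $\mathcal F$, and $SO^0(u^\perp)$ is transitive on $\mathcal F_u$.

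The next lemma is essentially in [Ve2].

**Lemma 4.1.** *Let $\Gamma\subset G$ be arithmetic, and let $P$ be a positive plane which is not rational. Let $K$ be a subcone of the positive cone $C\subset P^\perp$ which contains all vectors of $C$ near some isotropic ray. Then the closure of*
$$\{\gamma(P,\kappa)\mid\gamma\in\Gamma,\ \kappa\in K,\ \kappa^2=1\}$$
*is $\mathcal F$ if $P\cap\Lambda=0$, and contains $\mathcal F_u$ if $P\cap\Lambda=\mathbf Zu$.*

*Proof.* For an isotropic ray $\epsilon$ near the given one, let $N_\epsilon$ be the unipotent radical of its stabilizer in $SO^0(P^\perp)$. The orbits of $N_\epsilon$ on unit vectors are the horospheres centered at $\epsilon$. Those sufficiently close to $\epsilon$ lie in $K$.

By Ratner's theorem [Rat; Sh, Proposition 3.2], the closure of $\Gamma N_\epsilon$ in $G$ is $\Gamma L_\epsilon$. Here $L_\epsilon\supset N_\epsilon$ is the identity component of the real points of a $\mathbf Q$-subgroup. There are countably many $\mathbf Q$-subgroups, so $L_\epsilon=L_{\epsilon'}=:L$ for two distinct rays. The groups $N_\epsilon$ and $N_{\epsilon'}$ generate $SO^0(P^\perp)$. Hence
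$$\mathrm{Lie}\,L=\mathfrak{so}(P^\perp)\oplus(A\otimes P^\perp)\oplus\mathfrak r$$
for subspaces $A\subset P$ and $\mathfrak r\subset\mathfrak{so}(P)$. There are three cases.

- If $A=0$, then $P$ is the fixed space of the derived group of $L$. So $P$ is rational, which is excluded.
- If $A$ is a line, then $\mathfrak r=0$ and $L=SO^0(u^\perp)$, where $u$ spans $P\cap A^\perp$. This line is the fixed space of $L$, so it is rational.
- If $A=P$, then $L=G$.

Choose $\kappa$ with $N_\epsilon\kappa\subset K$. The closure in question contains $L\cdot(P,\kappa)$, which proves the lemma. ∎

*Proof of Proposition 2.2.* Let $(x,y)$ be the given point, with $x=(X,B^{0,2})$. In the transverse case we take for $B$ the class used in §2. Let $Z^B\subset Z_\varphi$ be the subset where $c$ is the $(0,2)$-part of this fixed $B$. It is the space of pairs $(X',Y')$ whose periods correspond under $\psi$. The group
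$$\Gamma=\{\gamma\in G\cap\mathrm{Mon}\mid e^B\gamma e^{-B}\in\Gamma_\varphi\}$$
is arithmetic, acts on $Z^B$, and preserves good points.

We first show that $Z^B$ has a good point. If $\varphi$ is transverse, then $Z^B=Z_\varphi$. If $\varphi$ is parabolic, take a neighborhood $\mathcal N\subset Z_\varphi$ as in Lemma 3.1, and a point of it whose period plane contains no non-zero rational vector. At this point, every finite index sublattice of $\Lambda$ has dense image in $H^{0,2}$. So some translate $e^\lambda\mathcal N$, with $e^\lambda\in\Gamma_\varphi$, meets $Z^B$. Algebraic points are dense in $Z^B$, so we obtain a good point.

Now let $(X_0,Y_0)\in Z^B$ be good, and let $\mathcal N\subset Z^B$ be a neighborhood as in Lemma 3.1. Choose $(X_1,Y_1)\in\mathcal N$ with $NS(X_1)=0$. If $P_{X_0}$ contains a given non-zero $u\in\Lambda$, we may also require $u\in P_{X_1}$.

The Kähler cones of $X_1$ and $Y_1$ are their positive cones, and the Kähler condition is open in families. Hence there is a non-empty open set $\mathcal U\subset\mathcal F$ with the following property:

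> (∗) Every $(P,\kappa)\in\mathcal U$ comes from a pair $(X',Y')\in\mathcal N$ with $P_{X'}=P$, $\kappa\in K_{X'}$ and $\psi\kappa\in K_{Y'}$.

If $u\in P_{X_0}$, we can arrange that $\mathcal U$ meets $\mathcal F_u$.

Put $K=K_X\cap\psi^{-1}K_Y$, which is non-empty. All walls are defined by algebraic classes. So whether $\kappa\in C_X$ lies in $K$ depends only on its projection to $NS(X)_{\mathbf R}$. Let $h$ be the projection of an element of $K$. Since $X$ is non-maximal, there is $t\in T(X)_{\mathbf R}\cap P_X^\perp$ with $t^2=-h^2$. Then $K$ contains all vectors of $C_X$ near the isotropic ray of $h+t$. Also $P_X$ is not rational, so Lemma 4.1 applies.

Suppose that $\gamma(P_X,\kappa)\in\mathcal U$ for some $\gamma\in\Gamma$ and $\kappa\in K$. A point of $\mathfrak M$ or $\mathfrak M'$ is determined by its period and one Kähler class. So $\gamma(x,y)\in\mathcal N$ by (∗), and $(x,y)$ is good. By Lemma 4.1, this settles the case $P_X\cap\Lambda=0$.

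Suppose finally that $P_X\cap\Lambda=\mathbf Zu$. By the same argument, it suffices to find a good point of $Z^B$ whose period plane contains $u$. Choose a positive vector $h'\in\Lambda\cap u^\perp$ and put $T=e^B(h'^\perp)$.

A very general period in $\mathcal D_T$ has no non-zero rational vector in its plane, so it is good by the case just settled. By Lemma 3.2, all periods outside a proper analytic subset of $\mathcal D_T$ are good. The periods whose plane contains $e^Bu$ form a non-empty totally real submanifold of maximal dimension. Such a submanifold is not contained in a proper analytic subset, so one of these periods is good. ∎

We turn to isotropic operators. If $\varphi$ is isotropic, then $I=\langle\beta,v\rangle$ equals $\langle\beta,f\rangle$ for an isotropic $f\in\Lambda$. At each point of $Z_\varphi$ the class $f$ has type $(1,1)$, and one of $\pm f$ lies in $\overline{C_X}$.

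**Lemma 4.2.** *Let $\varphi$ be isotropic and realized. Choose the sign of $f$ so that $f\in\overline{C_X}$ at some good point. Let $T$ be any rational complement of $I$ in $I^\perp$, and let $\mathcal D_T$ be the component of its period domain on which $f\in\overline{C_X}$. Then all periods outside a proper analytic subset of $\mathcal D_T$ are good.*

*Proof.* The space $T$ has signature $(2,b-4)$. The periods orthogonal to $I$ are the lines $\mathbf C(\omega+\xi)$, where $\mathbf C\omega$ is a period of $T$ and $\xi\in I_{\mathbf C}$. Lemma 3.1 gives an open set $\mathcal V$ of these in which all algebraic periods are good. It projects onto an open subset of $\mathcal D_T$.

For $m,m'$ in a suitable lattice of $T$, the isometry $E_{\beta,m}E_{f,m'}$ lies in $\Gamma_\varphi$. It sends $\omega$ to
$$\omega-(\omega,m)\beta-(\omega,m')f.$$
If the plane of $\omega$ contains no non-zero rational vector, these vectors are dense in $\omega+I_{\mathbf C}$. So every such $\mathbf C\omega$ in the projection of $\mathcal V$ is good. Now apply Lemma 3.2. ∎

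**Lemma 4.3.** *Let $\varphi_1,\varphi_2$ be composable realized operators, at least one of which is not isotropic. Then $\varphi_2\varphi_1$ is realized.*

*Proof.* The inverse of a realized operator is realized and is of the same kind. So we may assume that $\varphi_2$ is not isotropic.

We work in the extended lattice of the middle component. If $\varphi_2$ is transverse, write $\varphi_2^{-1}\beta\in\mathbf Qe^B\alpha$. Otherwise put $B=0$. Let $\lambda$ be the orthogonal projection of $\varphi_1\beta$ to $e^B\Lambda_{\mathbf Q}$. This space has signature $(3,b-3)$. Whatever the sign of $\lambda^2$, it contains a rational subspace $T\perp\lambda$ of signature $(2,b-4)$. This $T$ is orthogonal to $\varphi_1\beta$, $\beta$ and $\varphi_2^{-1}\beta$.

There is a good point $(x_0,x_1)$ of $\varphi_1$ with $T(x_1)=T$. If $\varphi_1$ is not isotropic, this follows from Proposition 2.2. If it is isotropic, then $\varphi_1^{-1}T$ is a complement as in Lemma 4.2, and we use that lemma.

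Choose $x_2$ matched with $x_1$ for $\varphi_2$. Since $\dim T\ge3$, the point $(x_1,x_2)$ is good by Proposition 2.2. Hence $(x_0,x_2)$ is good for $\varphi_2\varphi_1$. ∎

**Lemma 4.4.** *If $\varphi$ is isotropic and realized, then $\varphi\gamma^{-1}\varphi^{-1}$ is transverse and realized for some $\gamma\in\mathrm{Mon}$.*

*Proof.* Take $f$ as in Lemma 4.2. Choose an isotropic $f_1\in\Lambda$ with $(f,f_1)\neq0$, and put $\Lambda_0=\Lambda\cap\langle f,f_1\rangle^\perp$. Fix $m>0$ such that $E_{f_1,a}\in\mathrm{Mon}$ for all $a\in m\Lambda_0$.

Let $a=ma_0$, where $a_0\in\Lambda_0$ is primitive and $a_0^2\ll0$. Put $\gamma=E_{f_1,a}$ and $f'=\gamma f$. Then
$$f'=f+(f,f_1)a-\tfrac12a^2(f,f_1)f_1,\qquad(f,f')=-\tfrac12a^2(f,f_1)^2\gg0 .$$

Suppose that $z=pf+qf'\in\Lambda$ with $p,q\in\mathbf Q$. Its projection $q(f,f_1)a$ lies in the dual lattice of $\Lambda_0$. Since $a_0$ is primitive, the denominator of $q$ is bounded independently of $a_0$. The same then holds for $p$. As $z^2=2pq(f,f')$, the plane $\langle f,f'\rangle$ contains no element of $\mathcal W$ once $-a_0^2$ is large.

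Let $T=\langle f,f'\rangle^\perp\subset\Lambda_{\mathbf Q}$. It is a complement as in Lemma 4.2 both for $\varphi$ and for $\varphi\gamma^{-1}$. The lemma selects the same component $\mathcal D_T$ in both cases, because $(f,f')>0$. So a very general period of $\mathcal D_T$ is good for both operators.

This period has no walls, so only one point of $\tilde{\mathfrak M}$ lies over it. We may therefore compose the two equivalences, and $\varphi\gamma^{-1}\varphi^{-1}$ is realized. It is transverse because $(v,\gamma v)$ is a non-zero multiple of $(f,f')$. ∎

*Proof of Proposition 2.3.* Fix a connected component of $\mathcal G$. Its generators are realized by definition. If they are all parabolic, Lemma 4.3 finishes the proof.

Otherwise, by Lemma 4.4, the component contains a transverse realized morphism $\chi$. Let $\varphi$ be a realized morphism ending at the source of $\chi$. By Lemma 4.3, $\chi e^\lambda\varphi$ is realized for all $\lambda\in\Lambda$. The vectors $e^{-\lambda}\chi^{-1}\beta$ span $\tilde\Lambda_{\mathbf Q}$, so one of them is not orthogonal to $\varphi\beta$. For that $\lambda$, the morphism $\chi e^\lambda\varphi$ is transverse. Applying this along the generators, we see that a transverse realized morphism starts at every object of the component.

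Now let $\varphi_1,\varphi_2$ be any composable realized morphisms. As above, choose a transverse realized $\chi$ starting at the middle object such that $\chi\varphi_1$ is transverse. By Lemma 4.3, both $\chi\varphi_1$ and $\varphi_2\chi^{-1}$ are realized, and so is their product $\varphi_2\varphi_1$. This proves the first assertion.

For the second, let $\chi:\mathfrak M\to\mathfrak M'$ be transverse. The group $\mathcal G(\mathfrak M,\mathfrak M)$ contains $\Pi$ and $\chi^{-1}\Pi'\chi$. These are arithmetic subgroups of the stabilizers of two non-orthogonal isotropic vectors. So they contain arithmetic subgroups of the unipotent radicals of two opposite minimal parabolic $\mathbf Q$-subgroups of $SO(\tilde\Lambda)$.

By Meyer's theorem, $SO(\tilde\Lambda)$ has $\mathbf Q$-rank at least two. In a simple group of $\mathbf Q$-rank at least two, such a pair of subgroups, taken inside the integral points, generates an arithmetic group [Va, Rag]. ∎

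*Proof of Proposition 2.4.* The walls are locally finite. So we may assume that $K_X$ and $K_{X'}$ are adjacent along $z^\perp$, with $z\in\mathcal W\cap NS(X)$.

Write $x=(X,B^{0,2})$ and choose $h\in NS(X)\cap z^\perp$ with $h^2>0$. In (2.1), take $a=k(z+mh)$ with $m\gg0$. Then $\chi_a\in\Delta$ is transverse, and
$$w_a=r\alpha+\lambda+s\beta\in\tilde\Lambda,\qquad r=\tfrac12a^2,\quad\lambda=a+rB .$$
Let $\psi$ be the isometry of $\Lambda_{\mathbf Q}$ attached to $\chi_a$. We claim that $\psi(z)$ is not proportional to an element of $\mathcal W$.

Suppose that $t\psi(z)\in\mathcal W$. Then $t^2z^2$ is a bounded negative integer, so $t$ belongs to a finite set independent of $m$. Up to sign, $\psi(z)$ is the class of $\chi_a\tilde z$ modulo $\beta$, where $\tilde z=z+\frac{(z,\lambda)}{r}\beta$.

The vector $\nu=(z,\lambda)\alpha+sz$ is integral and orthogonal to $w_a$. So $\chi_a\nu$ defines an element of $\Lambda$, and $t(\tilde z,\nu)\in\mathbf Z$. On the other hand,
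$$(\tilde z,\nu)=sz^2-\frac{(z,\lambda)^2}{r}=sz^2-\frac{(z,a)^2}{r}-2(z,a)(z,B)-r(z,B)^2 .$$
Here $(z,a)=kz^2$ is a fixed non-zero integer, and the integer $r$ tends to infinity with $m$. So the denominator of $(\tilde z,\nu)$ tends to infinity. This contradiction proves the claim.

By the claim, $\psi$ sends a very general point of the common face of $K_X$ and $K_{X'}$ into the interior of a chamber $K_{X''}$. The corresponding point $x''$ is matched with both $x$ and $x'$ for $\chi_a$. By Propositions 2.2 and 2.3, both $(x,x'')$ and $(x',x'')$ are good for $\chi_a$. Hence $(x,x')$ is good for the identity. ∎

This completes the proof of Theorem 2.1.

## §5. First Application

In this section $X$ is projective, of non-parabolic type, and $\rho(X)<b-2$. The first corollary extends the result of [HLOY2] and [Pl] for K3 surfaces.

**Corollary 5.1.** *The operators induced by autoequivalences of $D(X)$ are exactly the elements of $\mathcal G(\mathfrak M,\mathfrak M)$ which preserve $\mathbf C\sigma$. They include a finite index subgroup of the group of Hodge isometries of $\tilde\Lambda$. In particular, $D(X)$ has an autoequivalence whose kernel has non-zero rank.*

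*Proof.* The first two assertions follow from Theorem 2.1 and Proposition 2.3. For the last, take $\chi_a\in\Delta$ as in (2.1), with $B=0$ and $a^2\neq0$. By Theorem 1.2, the rank of the kernel is a non-zero multiple of $(\chi_a\beta,\beta)^n$, which does not vanish. ∎

The existence of such an autoequivalence is posed as an open question for $K3^{[n]}$ type in [MSY].

A K3 surface of Picard number one and degree $2d>2$ has $2^{\tau(d)-1}$ FM partners [Og]. They can be obtained by moving the period with isometries of the transcendental lattice [HLOY1, §3]. The same construction now works in higher dimension. The lattice hypothesis below holds for all known deformation types.

**Corollary 5.2.** *Fix a non-parabolic deformation type whose lattice $\Lambda$ contains $U^{\oplus2}$. There is a constant $c>0$ such that every $X$ of this type with $NS(X)=\mathbf Zh$ and $h^2=2d>0$ has at least $c\cdot2^{\tau(d)}$ pairwise non-birational FM partners.*

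*Proof.* Put $T=h^\perp\subset\Lambda$ and $N=\mathbf Z\alpha\oplus\mathbf Zh\oplus\mathbf Z\beta$. Let $\Sigma$ be the set of primes which divide $d$ but not $2\det\Lambda$. For $p\in\Sigma$, the $p$-parts of the discriminant groups of $T$ and $N$ are non-trivial, cyclic, and glued to each other. Their isometry groups are $\{\pm1\}$. So the stabilizer $O_T$ of $T$ in $O(\tilde\Lambda)$ has a homomorphism
$$\mathrm{sgn}:O_T\to\{\pm1\}^\Sigma .$$

By Eichler's criterion, $T$ contains a copy of $U$, as does $N$. So every isometry of either discriminant group lifts to the lattice [Ni, Theorem 1.14.2]. Choose lifts which act by the same prescribed signs at the primes of $\Sigma$, and trivially at the other primes. They glue to an isometry of $\tilde\Lambda$. Hence $\mathrm{sgn}$ is surjective, and $\mathrm{sgn}(\Delta\cap O_T)$ has index at most $[O(\tilde\Lambda):\Delta]$.

For $\gamma\in\Delta\cap O_T$, let $Y_\gamma\in\mathfrak M$ have period $\gamma\sigma$. Then $NS(Y_\gamma)=\mathbf Zh$, and $Y_\gamma$ is an FM partner of $X$ by Theorem 2.1.

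Suppose that $Y_\gamma$ and $Y_{\gamma'}$ are birational. Then there is $\eta\in O(\Lambda)$ with $\eta h=\pm h$ and $\eta\gamma\sigma\in\mathbf C\gamma'\sigma$. We have $\mathrm{sgn}\,\eta=\pm(1,\dots,1)$, and $\gamma'^{-1}\eta\gamma$ restricts to a Hodge isometry of $T(X)$. These Hodge isometries form a finite cyclic group, whose order is bounded by a number $m_0$ depending only on $b$. So each birational class accounts for at most $2m_0$ values of $\mathrm{sgn}\,\gamma$. Since $|\Sigma|\ge\tau(d)-\tau(2|\det\Lambda|)$, the corollary follows. ∎

## §6. Second Application

Here we again allow every deformation type with $b_2\ge5$. The following is a derived analogue of the theorem of Matsusaka and Mumford.

**Corollary 6.1.** *Let $\mathcal X\to S$ and $\mathcal Y\to S$ be smooth projective families of hyperkähler manifolds over a connected complex manifold. Suppose that $D(\mathcal X_s)\simeq D(\mathcal Y_s)$ for all $s$ in a non-meagre subset of $S$. Then every fibre $\mathcal X_s$ of non-maximal Picard number is derived equivalent to a hyperkähler birational model of $\mathcal Y_s$. If the type is non-parabolic, it is derived equivalent to $\mathcal Y_s$ itself.*

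*Proof.* Pass to the universal cover of $S$ and mark both families. There are only countably many operators. So by Theorem 1.2, a single $\varphi\in\mathcal G$ matches the two periods on a non-meagre subset. The locus where it does so is closed and analytic, so it is the whole base. Now apply Theorem 2.1 to each fibre. ∎

When the Picard number is maximal, the period plane is rational and its monodromy orbit is closed, so Lemma 4.1 gives no information.

**Question 6.2.** *Does Theorem 2.1 hold in maximal Picard number? Is every deformation type non-parabolic?*
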